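# Universal cumulants of the current in non-gradient lattice gases on a ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We obtain the large-size asymptotics of all joint cumulants of the integrated current and of the activity for nearest-neighbour exclusion processes on a ring. The rates can be any positive, local, translation invariant rates reversible for the uniform measure. Neither integrability nor the gradient condition is assumed. We prove that the cumulants are given by the scaling function of Appert-Rolland, Derrida, Lecomte and van Wijland, evaluated with the Green–Kubo transport coefficients. We also find the leading finite-size correction to the conductivity.

## I. INTRODUCTION

The symmetric simple exclusion process (SSEP) has two special properties. It is solvable by the Bethe ansatz, and its instantaneous current is a lattice gradient. A generic change of the hopping rates destroys both. The system remains diffusive, but its diffusion coefficient $D$ and conductivity $\sigma$ are then given only by a variational formula.

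Appert-Rolland, Derrida, Lecomte and van Wijland [1] found that the cumulants of the current and of the activity of the SSEP on a large ring are generated by a single function $\mathcal F$. From a Gaussian expansion of the macroscopic fluctuation theory [2], they predicted that $\mathcal F$ governs the current of any diffusive system with one conserved field. This prediction does not follow from a hydrodynamic large deviation principle, because $\mathcal F$ enters at relative order $1/L$ on a ring of $L$ sites.

The same function was later obtained by the Bethe ansatz for weakly asymmetric exclusion [3], and by fluctuating hydrodynamics for some open systems [4]. The related correlations, predicted in [5], were established for weakly asymmetric exclusion in a range of parameters by Dagallier [6]. For non-gradient exclusion, Varadhan's method [7] gives the hydrodynamic limit [8]. More recent results include an algebraic rate of convergence for the finite-volume conductivity [9], the decay of variances [10], and the equilibrium fluctuations of the quadratic field [11]. These do not determine the higher cumulants of the current.

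In the present work we prove the prediction of [1], for cumulants of every order, without the gradient condition. Section II states the result. Section III transforms the tilted generator into an operator with explicit perturbations, whose eigenvalue is computed in Sec. IV. The main estimate, a decay bound for the current in all $L^p$ norms, is derived in the appendices.

## II. THE CUMULANTS OF THE CURRENT AND OF THE ACTIVITY

### A. The model

Consider $N$ particles on a ring of $L$ sites, with occupation numbers $\eta_x\in\{0,1\}$ and $\rho_L=N/L\to\rho\in(0,1)$. Write $f^x$ for the function $f$ evaluated after exchanging $\eta_x$ and $\eta_{x+1}$. Let $\nabla_xf=f^x-f$ and $\xi_x=\eta_x-\eta_{x+1}$, and let $\tau_x$ be the shift. The generator is

$$\mathcal L=\sum_x c_x\nabla_x,\qquad c_x=\tau_xc_0. \tag{1}$$

Here $c_0$ is any strictly positive local function that does not depend on $\eta_0,\eta_1$. The instantaneous current is $j=c_0\xi_0$. For example, if $c_0=1+\eta_{-1}\eta_2$, then $\sum_x\tau_xj$ is not identically zero, so $j$ is not a gradient.

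For a local function $F$, put $\Gamma F=\sum_y\tau_yF$ and $\omega^F_x=\xi_x+\nabla_x\Gamma F$. Let $\langle\cdot\rangle_\rho$ be the Bernoulli average and $\chi=\rho(1-\rho)$. The transport coefficients and the mean activity per site are

$$\sigma_F(\rho)=\langle c_0(\omega_0^F)^2\rangle_\rho,\qquad \sigma=\inf_F\sigma_F,\qquad D=\frac{\sigma}{2\chi},\qquad \kappa=\langle c_0\xi_0^2\rangle_\rho. \tag{2}$$

Let $Q$ be the total displacement of the particles during a time $t$, and $K$ their total number of jumps. The long-time cumulants per unit time are the derivatives at the origin of

$$\psi(s_1,s_2)=\lim_{t\to\infty}t^{-1}\ln\langle e^{s_1Q+s_2K}\rangle. \tag{3}$$

This function is the principal eigenvalue of the tilted generator $f\mapsto\sum_xc_x\xi_x^2(e^{s_1\xi_x+s_2}f^x-f)$.

### B. The scaling form

The function found in [1] is

$$\mathcal F(u)=-4\sum_{n\ge1}\left[n\pi\sqrt{n^2\pi^2-2u}-n^2\pi^2+u\right]=\sum_{k\ge2}\frac{B_{2k-2}}{(k-1)!\,k!}(-2u)^k, \tag{4}$$

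where the $B_n$ are the Bernoulli numbers. Set

$$\gamma=\tfrac12\sigma''(\rho)\mu^2+\kappa''(\rho)z,\qquad u=\frac{\sigma\gamma}{8D^2}.$$

**Theorem.** *For every model (1), as $L\to\infty$,*

$$L^2\psi\Big(\frac\mu L,\frac z{L^2}\Big)-L\Big[\frac{\mu^2}2\sigma(\rho_L)+z\,\kappa(\rho_L)\Big]\longrightarrow D\,[\mathcal F(u)-2u], \tag{5}$$

*in the sense that every Taylor coefficient at $\mu=z=0$ converges.*

Cumulants odd in $Q$ vanish by reversibility. For $k=m+n\ge2$, (5) gives

$$\lim_{L\to\infty}\lim_{t\to\infty}\frac{\langle Q^{2m}K^n\rangle_c}{t\,L^{2k-2}}=D\,\frac{(2m)!\,B_{2k-2}}{m!\,(k-1)!}\left(\frac{-\sigma\sigma''}{8D^2}\right)^m\left(\frac{-\sigma\kappa''}{4D^2}\right)^n. \tag{6}$$

The case $n=0$ is the formula predicted in [1]. The first two nonzero cumulants of the current are, for $t\to\infty$,

$$\frac{\langle Q^2\rangle_c}{t}=L\sigma(\rho_L)-\frac{\chi\sigma''}2+o(1),\qquad \frac{\langle Q^4\rangle_c}t=\frac{(\sigma\sigma'')^2}{32D^3}L^2+o(L^2). \tag{7}$$

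In the hydrodynamic calculation of [1], the constant term of the variance depends on the cut-offs and is fixed from the solution of the SSEP. Equation (7) gives it for all the models (1). For the SSEP, $D=1$ and $\sigma=\kappa=2\chi$, and (6), (7) agree with the exact cumulants of [1].

### C. Notation and known results

On the ring, $\langle\cdot\rangle$ is the uniform average over configurations of $N$ particles, $\|f\|^2=\langle f^2\rangle$, and $\bar\eta_x=\eta_x-\rho_L$. The norms $\|\cdot\|_p$ always refer to the Bernoulli measure with the density under consideration. A function has *degree* $m$ if it is a linear combination of products of $m$ distinct $\bar\eta_x$.

For an interval $B$, let $\Pi_B$ average over the permutations of its sites. Let $\mathcal E_B(f)$ be the sum of $\|\nabla_xf\|^2$ over its bonds, and $\mathcal E(f)$ the sum over all bonds. We put

$$\|f\|_B^2=\|f\|^2+|B|^2\mathcal E_B(f),\qquad \|f\|_+^2=\|f\|^2+L^2\mathcal E(f).$$

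A *flow* is a family of functions $\varphi_x$ with $(\varphi_x)^x=-\varphi_x$. Its *divergence* is $\sum_x\varphi_x$. Exchanging two sites gives $\langle\varphi_xf\rangle=-\frac12\langle\varphi_x\nabla_xf\rangle$ and

$$A_\varphi(g,f):=\sum_x\langle\varphi_x\,g f^x\rangle=\frac12\sum_x\langle\varphi_x(g\nabla_xf-f\nabla_xg)\rangle. \tag{8}$$

If a flow lives on the bonds of $B$, then $\Pi_B$ annihilates its divergence.

We use the following published results. Constants are uniform for densities in compact subsets of $(0,1)$.

1. *Spectral gap and logarithmic Sobolev inequality* [12,13]. One has $\|f-\Pi_Bf\|^2\le C|B|^2\mathcal E_B(f)$. On the ring, $\langle f^2\ln(f^2/\|f\|^2)\rangle\le CL^2\mathcal E(f)$.
2. *Hypercontractivity* [14]. If $f$ has degree $m$, then $\|f\|_p\le C_p^m\|f\|_2$.
3. *Liggett's inequality* [15, Prop. VIII.1.7]. For finitely many SSEP particles on $\mathbb Z$, the probability that all lie in a given set at time $t$ is at most that for independent walkers.
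4. *Gradient replacement* [8, Sec. 5]. Let $F$ be local and $S_n=\sum_{y=1}^n\tau_y(j+\mathcal LF-D\xi_0)$. Let $\mathcal L_B$ be the generator restricted to the bonds of $[1,n]$, enlarged by a fixed margin. Then $n^{-1}\langle S_n(-\mathcal L_B)^{-1}S_n\rangle_\rho\to(\sigma_F-\sigma)/2$.
5. *Regularity* [16]. The positive function $D(\rho)$ is smooth.

## III. REDUCTION OF THE TILTED GENERATOR

An $L$-dependent function is called *tame* if its supremum is bounded by a power of $L$. It is *admissible* if, in addition, its norm $\|\cdot\|_+$ stays bounded.

We write $X\lesssim Y$ if $X\le CL^\epsilon Y+CL^{-A}$ for all $\epsilon,A>0$, with $C$ independent of $L$. For a tame $U$, we write $U\prec a$ if $\|U\|_p\lesssim a$ for all finite $p$, at density $\rho_L$.

The Bernoulli measure gives probability at least $1/(L+1)$ to having $N$ particles. Hence $U\prec a$ implies $|U|\le L^\epsilon a$ on the ring, outside an event of probability smaller than any power of $1/L$. In particular, $\|Uf\|\lesssim a\|f\|$ for every tame $f$.

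### A. The corrector

Let $P_t$ be the semigroup on $\mathbb Z$ and let $\phi_x=(\eta_{x-1}+\eta_{x+2})\xi_x$. Both $\xi_0$ and $\phi_0$ are gradients. Appendix C shows that there are locally bounded coefficients $\alpha(\rho),\beta(\rho)$ such that

$$\hat\jmath=j-\alpha\xi_0-\beta\phi_0\qquad\text{satisfies}\qquad\|P_t\hat\jmath\|_p\le C_{p,\epsilon}(1+t)^{-5/4+\epsilon} \tag{9}$$

for all $p<\infty$ and $\epsilon>0$, locally uniformly in the density. We use (9) at density $\rho_L$.

Fix a power of two $\ell$ of order $L^{3/5}$. Let $E_r$ be the Bernoulli conditional expectation given the sites $|x|\le r$. For $R=1,2,4,\dots,\ell$, put $\bar R=R\lceil\ln L\rceil^2$ and

$$G_R=E_{\bar R}\int_{R^2/4}^{R^2}P_t\hat\jmath\,dt,\qquad F_R=\sum_{r\le R}G_r,\qquad w_R=\hat\jmath+\mathcal LF_R.$$

For $R=1$ the integral starts at $0$, and $F_{1/2}=0$. These functions are local, so they are also defined on the ring.

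By the localization bound (B1), removing $E_{\bar R}$ changes $G_R$ and $\mathcal LG_R$ by less than any power of $1/L$ in $L^p$. Therefore (9) gives

$$G_R\prec R^{-1/2},\qquad w_R\prec R^{-5/2},\qquad \mathcal LG_R\prec R^{-5/2},\qquad \omega_x:=\omega_x^{F_\ell}\prec\ell^{1/2}. \tag{10}$$

Conjugating the tilted generator by $e^{s_1\Gamma F_\ell}$ replaces $\xi_x$ by $\omega_x$ in the exponent and preserves the spectrum. So $L^2\psi(\mu/L,z/L^2)$ is the principal eigenvalue of the bilinear form

$$L^2\langle g\mathcal Lf\rangle+\sum_{(a,b)\ne(0,0)}\frac{\mu^az^b}{a!\,b!}T_{ab}(g,f),\qquad T_{ab}=L^{2-a-2b}\sum_x\langle c_x\xi_x^2\omega_x^a\,gf^x\rangle. \tag{11}$$

Let $V=\sum_x\bar\eta_x\bar\eta_{x+1}$. The rest of this section proves that, for admissible $f,g$,

$$\begin{aligned}
T_{10}&=L\,(\alpha A_\xi+\beta A_\phi)(g,f)+o(1),\\
T_{20}&=L\sigma(\rho_L)\langle gf\rangle+\tfrac12\sigma''\langle Vgf\rangle+o(1),\\
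T_{01}&=L\kappa(\rho_L)\langle gf\rangle+\tfrac12\kappa''\langle Vgf\rangle+o(1),
\end{aligned} \tag{12}$$

and that all other $T_{ab}$ tend to zero. We use the boundedness of $\langle Vgf\rangle$, proved independently in Sec. IV A.

### B. Estimates in a block

Say that a function $W$ of the sites of $B$ has *size* $a$ if $\Pi_B|W|\prec a$ and $\langle|W|f^2\rangle\lesssim a\|f\|_B^2$ for all tame $f$. This holds in particular if $W\prec a$.

**Gradients of the corrector.** Let $I$ be an interval with $|I|\ge\bar r$, and $U=\sum_{y\in I}\tau_yG_r$. In any block containing the support of $U$ with a fixed margin,

$$\sum_x(\nabla_xU)^2\quad\text{has size}\quad|I|\,r^{-2}. \tag{13}$$

To see this, start from $\sum_xc_x(\nabla_xU)^2=\mathcal LU^2-2U\mathcal LU$. Multiply by $f^2$, integrate the first term by parts, and apply the Cauchy–Schwarz inequality. This gives

$$\sum_x\langle c_x(\nabla_xU)^2f^2\rangle\le4\sum_{x,x+1\in B}\langle c_xU^2(\nabla_xf)^2\rangle+4\langle|U\mathcal LU|f^2\rangle.$$

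The same identity gives $\Pi_B\sum_xc_x(\nabla_xU)^2=-2\Pi_B(U\mathcal LU)$.

Now cut $I$ into pieces of length $\bar r$, the last possibly shorter. For one piece, $U\prec r^{1/2}$ and $U\mathcal LU\prec r^{-1}$. Each bond meets the supports of a bounded number of pieces. Summing gives the bounds $|I|r^{-2}\|f\|^2+r\mathcal E_B(f)$ and $|I|r^{-2}$, which imply (13).

Taking the whole ring for $I$ and summing over $r$, we also get, for admissible $f$,

$$\sum_x\langle\omega_x^2f^2\rangle\lesssim L. \tag{14}$$

**Replacement by the block average.** Let $W$ have size $a$ in $B$, with $|B|=n$. For admissible $f,g$,

$$\sum_x\big|\langle fg\,\tau_x(W-\Pi_BW)\rangle\big|\lesssim a\,n^{3/2}L^{-1/2}. \tag{15}$$

Indeed, write $f=f_0+f_1$ with $f_0=\Pi_Bf$, and likewise for $g$. The term $f_0g_0$ does not contribute. The spectral gap gives $\|f_1\|_B\le Cn\,\mathcal E_B(f)^{1/2}$. So the term $x=0$ is $\lesssim an[\mathcal E_B(f)^{1/2}+\mathcal E_B(g)^{1/2}]$. Finally, $\sum_x\mathcal E_{B+x}(f)^{1/2}\le C(n/L)^{1/2}$.

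**Second-order replacement.** Put $\tilde W(\rho')=\langle W\rangle_{\rho'}$. Under the same hypotheses,

$$\Big|\Big\langle fg\,\big[\Gamma W-L\tilde W(\rho_L)-\tfrac12\tilde W''(\rho_L)V\big]\Big\rangle\Big|\lesssim a\,n^{3/2}L^{-1/2}. \tag{16}$$

We follow the doubling argument of Gonçalves and Jara [17]. Take $B=[1,n]$ and write $\Pi_r=\Pi_{[1,r]}$. By (15), $W$ may be replaced by $\Pi_nW$. The degree $m$ part of this function is $\tilde W^{(m)}\Pi_n(\bar\eta_1\cdots\bar\eta_m)/m!$. Orthogonality gives

$$\|\Pi_r(\bar\eta_1\cdots\bar\eta_m)\|_2^2=\chi^m\binom rm^{-1},\qquad|\tilde W^{(m)}|\le C_mn^{m/2}\|\Pi_nW\|_2. \tag{17}$$

The part of degree one drops out because $\sum_x\bar\eta_x=0$.

For degree two, $\Pi_r(\bar\eta_1\bar\eta_2)\prec1/r$ and $|\tilde W''|\lesssim an$. Applying (15) to successive differences along $r=2,4,\dots,n$ replaces $\Pi_n(\bar\eta_1\bar\eta_2)$ by $\bar\eta_1\bar\eta_2$, within the stated error.

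Let $v$ be the part of degree at least three. Then $\Pi_rv\prec a(n/r)^{3/2}$ for $r\ge n$. For large $r/n$ this follows by summing (17) over degrees with hypercontractivity, and for bounded $r/n$ it follows from $v\prec a$. Apply (15) along $r=n,2n,\dots$, and bound the last term, with $L/2<r\le L$, directly. Each step costs $an^{3/2}L^{-1/2}$, which proves (16).

### C. The second-order terms

Since $\omega_x^2$ is invariant under the exchange,

$$T_{20}=\sum_x\langle c_x\omega_x^2gf\rangle-\frac12\sum_x\langle c_x\omega_x^2\nabla_xg\nabla_xf\rangle.$$

The second sum is $\lesssim\ell/L^2$. In the first, write $\sum_xc_x\omega_x^2=\Gamma(c_0\xi_0^2)+\sum_{R\le\ell}\Gamma W_R$, where

$$W_R=\frac1{\bar R}\sum_{x=1}^{\bar R}c_x\big(\omega_x^{F_R}+\omega_x^{F_{R/2}}\big)\nabla_x\Gamma G_R.$$

By (13), the sums of squares of the last two factors have sizes $R$ and $1/R$, in a block of length $C\bar R$. So $W_R$ has size $1/R$. Then (16) gives the second line of (12), with an error $\lesssim(\ell/L)^{1/2}$, but with $\sigma_{F_\ell}$ in place of $\sigma$.

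To compare these two functions, let $|\rho'-\rho_L|\le\delta:=\ell^{-3/4}$. On a block $B$ of $C\bar\ell$ sites, the relative density of the two Bernoulli measures has $L^2$ norm at most $(1+C\delta^2)^{|B|/2}\le C$. Our $L^p$ bounds for functions of $B$ therefore also hold at density $\rho'$.

For any local $H$, translation invariance and integration by parts give

$$\langle c_0\omega_0\nabla_0\Gamma H\rangle_{\rho'}=-2\sum_y\langle w_\ell\,\tau_yH\rangle_{\rho'},$$

because the gradients $\xi_0,\phi_0$ cancel in the sum. Now $w_\ell$ is the divergence of a flow in $B$. By the spectral gap, the right side is at most $C|B|^{3/2}\|w_\ell\|_2\|\nabla_0\Gamma H\|_2$ in absolute value. Minimizing $\sigma_{F_\ell+H}$ over $H$ yields

$$0\le\sigma_{F_\ell}(\rho')-\sigma(\rho')\le C|B|^3\|w_\ell\|_2^2\lesssim\ell^{-2}. \tag{18}$$

Also, (17) applied to each $W_R$ gives $|\sigma_{F_\ell}'''(\rho')|\lesssim\ell^{1/2}$. Thus $\sigma_{F_\ell}''(\rho_L)$ equals the second difference quotient of $\sigma$ with step $\delta$, up to an error $\lesssim\ell^{-2}\delta^{-2}+\ell^{1/2}\delta$. It follows that $\sigma''_{F_\ell}(\rho_L)\to\sigma''(\rho)$.

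Since $L\ell^{-2}$ is of order $L^{-1/5}$, the second line of (12) is proved. The third line follows in the same way from (16) with $W=c_0\xi_0^2$.

### D. The first-order term

Take $I=[1,\bar\ell]$ and consider the flow

$$\varphi_x=\mathbf 1_{x\in I}\,\tau_x\hat\jmath+c_x\nabla_x\sum_{y\in I}\tau_yF_\ell.$$

It lives in a block $B$ of length $C\bar\ell$, and its $L$ translates add up to $|I|(c_x\omega_x-\alpha\xi_x-\beta\phi_x)$. Its divergence is $w=\sum_{y\in I}\tau_yw_\ell\prec\ell^{-3/2}$. By (13), $\sum_x\varphi_x^2$ has size $\ell$.

With the decomposition used for (15),

$$A_\varphi(g,f)=\langle w(g_1f_0-g_0f_1)\rangle+A_\varphi(g_1,f_1).$$

Equation (8) and the spectral gap then give

$$|A_\varphi(g,f)|\lesssim\ell^{-1/2}\big[\mathcal E_B(f)^{1/2}+\mathcal E_B(g)^{1/2}\big]+\ell^{3/2}\big[\mathcal E_B(f)\mathcal E_B(g)\big]^{1/2}.$$

Sum over translates and multiply by $L/|I|$. The error in the first line of (12) is $\lesssim L^{1/2}/\ell+\ell^{3/2}/L$, which is of order $L^{-1/10}$ by the choice of $\ell$.

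### E. The higher orders

If $a+2b=3$, then $a$ is odd and $c_x\xi_x^2\omega_x^a$ is a flow. Equations (8), (10) and (14) give $|T_{ab}|\lesssim\ell L^{-3/2}$.

If $a+2b\ge4$, then (10) and (14) give $|T_{ab}|\lesssim L^{3-a-2b}\ell^{\max(a-2,0)/2}$. All these terms tend to zero.

## IV. THE LARGE $L$ LIMIT

Let $Y(h)=L^{-1/2}\sum_xh(x/L)\bar\eta_x$. For $n\ge1$, put $h_n(x)=\sqrt2\cos2\pi nx$ and $h_{-n}(x)=\sqrt2\sin2\pi nx$, and write $y_n=Y(h_n)$.

### A. The potential

Define $V_M=\sum_{0<|n|\le M}y_n^2-(2M+1)\chi(\rho_L)$. We show that, for fixed $M\ge0$ and large $L$,

$$|\langle(V-V_M)fg\rangle|\le C(M+1)^{-1/2}\|f\|_+\|g\|_+. \tag{19}$$

Put $C(r)=\sum_x\bar\eta_x\bar\eta_{x+r}$. Then $V=\frac12[C(1)+C(L-1)]$ and

$$V_M=\frac1L\sum_{r=1}^{L-1}\sum_{|n|\le M}e^{2\pi inr/L}\,C(r).$$

The weights in $V_M$ add up to $\theta=1-(2M+1)/L$. Since $C(r)-C(r+1)=\sum_x\xi_x\bar\eta_{x-r}$, summation by parts gives

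$$\theta V-V_M=\sum_x\xi_xZ_x,\qquad Z_x=\sum_{r=1}^{L-2}k(r)\bar\eta_{x-r},$$

where $k(r)=\sum_{n>M}\sin(2\pi nr/L)/(\pi n)+o(1)$ uniformly in $r$. In particular, $\sum_rk(r)^2\le CL/(M+1)$.

The occupation numbers are negatively associated, so $Z_x$ is sub-Gaussian with variance parameter $C\sum_rk(r)^2$. The entropy inequality and the logarithmic Sobolev inequality give $\|Z_xg\|^2\le CL(M+1)^{-1}\|g\|_+^2$.

The family $\xi_xZ_x$ is a flow. Integrating by parts therefore bounds $\theta V-V_M$ as in (19). The case $M=0$ shows that $V$ is a bounded form, so $\theta$ can be replaced by $1$.

### B. The drift

Let $\varphi$ be $\xi$ or $\phi$. These flows have zero divergence on the ring, so $A_\varphi(g,f)=\sum_x\langle\varphi_xg\nabla_xf\rangle$. For translation invariant $f,g$, we claim that

$$L\,|A_\varphi(g,f)|\le C\|f\|_+\|g\|_+. \tag{20}$$

We use a decomposition into cycles, as in proofs of the sector condition [18]. Write $\varphi_x=b_x\xi_x$, so that $\varphi_x\nabla_xf=b_x(2\eta_x-1)\nabla_xf$. The term without $\eta_x$ is a Dirichlet form, bounded by $C[\mathcal E(f)\mathcal E(g)]^{1/2}$.

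For the other term, let $m=1$ for $\xi$ and $m=2$ for $\phi$. Condition the sites $1,\dots,m$ to be occupied. Carry these particles $L-m$ steps to the right, using $m$ adjacent exchanges per step. Along the resulting path $\eta^{(i)}$, translation invariance gives

$$\mathbb E\sum_ig(\eta^{(i)})\big[f(\eta^{(i+1)})-f(\eta^{(i)})\big]=\frac{L-m}{L\langle\eta_1\cdots\eta_m\rangle}\sum_x\langle b_x\eta_x\,g\nabla_xf\rangle.$$

The path ends at a translate of its starting point, so $g(\eta^{(0)})$ may be subtracted from $g$. Each $\eta^{(i)}$ has a bounded density with respect to the uniform measure. The Cauchy–Schwarz inequality then bounds the left side by $CL[\mathcal E(f)\mathcal E(g)]^{1/2}$, proving (20).

Next, let $P$ be a polynomial in the variables $y_n^2+y_{-n}^2$. Evaluate it on the corrected fields $Y^F$ of (A1), with $F$ a fixed local function. Then $P(Y^F)$ is admissible and translation invariant. For every admissible $g$,

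$$LA_\varphi\big(g,P(Y^F)\big)\to0. \tag{21}$$

Indeed, with $v=\varphi_0\omega_0^F$, equation (A2) gives, in mean square,

$$L\sum_x\varphi_x\nabla_xP(Y^F)=\sum_n\partial_nP(Y^F)\,L^{-1/2}\sum_xh_n'(x/L)\tau_xv+o(1).$$

By (15), replacing $v$ by $\Pi_\ell v$ costs $\lesssim\ell^{3/2}/L$ when tested against $g$. The constant part sums to zero. The part of degree at least two is $\prec1/\ell$ by (17), and costs $\lesssim L^{1/2}/\ell$. What remains is $\tilde v'\sum_n\partial_nP(Y)\,Y(h_n')+o(1)$. This sum vanishes, because $P$ is invariant under rotations of each pair $(y_n,y_{-n})$.

### C. Derivation of (5)

Subtract from (11) the two terms of (12) proportional to $L\langle gf\rangle$, and call the resulting form $\mathbb T$. Its principal eigenvalue $\Lambda$ is the left side of (5). Let $g=\sum g_{ab}\mu^az^b$ be the left eigenvector, normalized by $\langle g\rangle=1$:

$$\mathbb T(g,f)=\Lambda\langle gf\rangle\qquad\text{for all }f. \tag{22}$$

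All identities below are read at a fixed finite order in $\mu,z$.

We first show that the $g_{ab}$ are admissible and the coefficients $\Lambda_{ab}$ bounded. The $g_{ab}$ are translation invariant. The gap is at least $1/(CL^2)$ and there are at most $2^L$ states. Hence $\mathcal L^{-1}$ has norm at most $CL^3$ on centred functions with the supremum norm, and (22) shows recursively that the $g_{ab}$ are tame.

Suppose the claim holds at lower orders. By (12), (19) and (20), all perturbation terms of $\mathbb T$ are bounded on translation invariant admissible functions. Taking $f=1$ in (22) bounds $\Lambda_{ab}$. Taking $f=g_{ab}/\max(1,\|g_{ab}\|_+)$, and using the gap, bounds $\|g_{ab}\|_+$. This completes the induction.

We now compare with a Gaussian eigenfunction of the kind used in [5,6]. On the modes $0<|n|\le M$, the operator $\mathcal G$ of Appendix A is

$$\mathcal G=\sum_n\lambda_n(\chi\partial_n^2-y_n\partial_n),\qquad\lambda_n=4\pi^2n^2D.$$

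Direct differentiation shows that $\mathcal G+\frac\gamma2V_M$, at density $\rho$, has the eigenfunction

$$\Phi_M=\exp\Big[\frac12\sum_{0<|n|\le M}a_n(y_n^2-\chi)\Big],\qquad a_n=\frac{1-\sqrt{1-2\chi\gamma/\lambda_n}}{2\chi},$$

with eigenvalue

$$\Lambda_M=-\frac{\chi\gamma}2+\sum_{n=1}^M\Big[\lambda_n-\sqrt{\lambda_n^2-2\chi\gamma\lambda_n}-\chi\gamma\Big]. \tag{23}$$

Each Taylor coefficient of $\Phi_M$ is a polynomial to which (21) applies. The coefficients of $a_n$ are $O(n^{-2})$, and $\sum_n\lambda_nn^{-4}<\infty$. So these polynomials have Gaussian $L^2$ norms and Dirichlet energies bounded uniformly in $M$.

Choose $F$ as in Appendix A, with accuracy $\varepsilon$, and put $f=\Phi_M(Y^F)$ in (22). By (A3), the limiting $\|\cdot\|_+$ norms of the coefficients of $f$ are bounded uniformly in $M$ and $\varepsilon$. Combining (12), (19), (21) and (A4), every coefficient of

$$(\Lambda-\Lambda_M)\,\langle g\,\Phi_M(Y^F)\rangle$$

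is at most $CM^{-1/2}+C_M\varepsilon+o(1)$ in absolute value.

The second factor has constant term $1$ and bounded coefficients, so it can be divided out. Let $L\to\infty$, then $\varepsilon\to0$, then $M\to\infty$. Since $\chi\gamma=4Du$, the limit of (23) is $D[\mathcal F(u)-2u]$. This proves (5). ∎

## V. CONCLUSION

The universal cumulants predicted in [1] hold for all the exclusion processes (1), with the Green–Kubo coefficients (2). The same function gives the cumulants of the activity and all mixed cumulants (6). The proof also determines the constant term (7) of the variance.

The theorem concerns cumulants of each fixed order. It does not assert convergence at finite $\mu,z$, where a dynamical phase transition may intervene. Non-product equilibrium measures and several conserved fields are not covered.

## APPENDIX A: POLYNOMIALS OF THE DENSITY FIELD

This appendix puts the method of [7,8] in the form we need. We treat two settings together: the ring, with $R=L$, and the line, with a scale $R\to\infty$ and Bernoulli density $\rho_R\to\rho$. On the line, brackets denote the Bernoulli average and test functions have compact support. Let $\|\cdot\|_-$ be the norm dual to $(\|f\|^2+R^2\mathcal E(f))^{1/2}$.

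For smooth $h$, put $h'_x=R[h((x+1)/R)-h(x/R)]$ and

$$Y(h)=R^{-1/2}\sum_xh(x/R)\bar\eta_x,\qquad Y^F(h)=Y(h)+R^{-3/2}\sum_xh'_x\tau_xF. \tag{A1}$$

Then $Y^F-Y=O(R^{-1/2})$, and

$$\nabla_xY^F(h)=R^{-3/2}h'_x\omega_x^F+O(R^{-5/2}),\qquad R^2\mathcal LY^F(h)=R^{1/2}\sum_xh'_x\tau_x(j+\mathcal LF). \tag{A2}$$

In both settings the fields converge to Gaussian variables with all their moments. The law of large numbers gives, in every moment,

$$R^2\sum_xc_x\nabla_xY^F(h_a)\nabla_xY^F(h_b)\to\sigma_F\int h_a'h_b'. \tag{A3}$$

For a polynomial $P$ in finitely many $Y(h_a)$, define

$$\mathcal GP=D\sum_aY(h_a'')\,\partial_aP+D\chi\sum_{a,b}\Big(\int h_a'h_b'\Big)\partial_a\partial_bP.$$

Given $0<\varepsilon<1$, choose $F$ with $\sigma_F(\rho)\le\sigma(\rho)+\varepsilon^2$. We show that

$$\limsup_{R\to\infty}\|R^2\mathcal LP(Y^F)-\mathcal GP(Y)\|_-\le C_P\,\varepsilon. \tag{A4}$$

Let $v=j+\mathcal LF-D\xi_0$. The flow $-n^{-1}c_x\nabla_x(-\mathcal L_B)^{-1}S_n$ on $B$ has divergence $S_n/n$. By gradient replacement, for a large fixed $n$ the sum of the $L^2$ norms of its components is at most $C\varepsilon$.

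The function $v$ is itself the divergence of a local flow. Subtracting from that flow the average of $n$ of its translates gives divergence $v-S_n/n$, and the translates of this difference sum to zero. Adding the two flows, we obtain a local flow $\varphi$ with

$$v=\sum_x\varphi_x,\qquad\bar\varphi:=\sum_x\tau_{-x}\varphi_x,\qquad\|\bar\varphi\|_2\le C\varepsilon.$$

Thus $R^2\mathcal LY^F(h)=DY(h'')+R^{1/2}\sum_x\Psi_x+o(1)$, where $\Psi_x=h'_x\tau_x\bar\varphi+O(1/R)$ is a flow on $O(R)$ bonds.

Expand $R^2\mathcal LP(Y^F)$ by Taylor's formula. Terms of order three and higher tend to zero. By (A3), the second-order term gives that of $\mathcal G$ up to $C_P\varepsilon^2$. The contribution of $\Psi$, tested against $g$ and integrated by parts, is at most

$$R\,\mathcal E(g)^{1/2}\Big\langle(\partial_aP)^2\,\frac1R\sum_x\Psi_x^2\Big\rangle^{1/2}+\|g\|\,\Big\|R^{1/2}\sum_x\Psi_x\nabla_x\partial_aP\Big\|.$$

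By (A2) and the law of large numbers, the two averages are controlled in the limit by $\|\bar\varphi\|_2$ and $|\langle\bar\varphi\,\omega_0^F\rangle_\rho|$. Both are at most $C\varepsilon$, which proves (A4).

## APPENDIX B: THE SEMIGROUP ON THE DIFFUSIVE SCALE

On the line, expand $v=\sum_A\hat v(A)\zeta_A$ in the orthonormal basis $\zeta_A=\prod_{x\in A}(\bar\eta_x/\sqrt\chi)$. Let $\pi_m$ be the projection on degree $m$.

**Localization.** For $2\le p<\infty$,

$$\|(1-E_{r+d})P_tE_r\|_{p\to p}\le Ce^{-d/(C\sqrt{1+t})}. \tag{B1}$$

Estimates of this type go back to [19]. Define the operator $\mathsf r$ by $\mathsf r\zeta_A=(\max_{x\in A}|x|)\zeta_A$ and $\mathsf r1=0$. The nonnegative operator $H_x=-c_x\nabla_x$ vanishes on the subspace $\mathsf r<|x|-C$, and preserves each eigenspace with $\mathsf r>|x|+C$. Being self-adjoint, it also preserves the remaining subspace.

Let $J=e^{\theta\min(\mathsf r,r+d)}$ with $\theta\le1$. The term of $JH_xJ^{-1}$ linear in $\theta$ is antisymmetric. So its symmetric part is at least $-C\theta^2\mathbf 1_{|\mathsf r-|x||\le C}$. Summing over $x$ gives $\|JP_tJ^{-1}\|_{2\to2}\le e^{C\theta^2t}$. Taking $\theta=(1+t)^{-1/2}$ proves (B1) for $p=2$. Interpolation with $L^\infty$ gives the general case.

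**Strong convergence.** For $A=\{x_1<\dots<x_m\}$, let $\iota_R\zeta_A$ be $R^{m/2}$ times the indicator of $\prod_i[x_i/R,(x_i+1)/R)$. This defines an isometry into the Fock space $\bigoplus_mL^2(x_1<\dots<x_m)$, whose kernels we extend symmetrically. Let $S_t$ act as $e^{tD\partial^2}$ in each variable.

Under $\iota_R$, multiplication of a field polynomial by $Y(h)$ converges to a creation operator plus an annihilation operator. So $\iota_RP(Y)$ converges to the same polynomial of white noise. These polynomials form a core for the generator of $S_t$, which acts on them as $\mathcal G$.

Since $\varepsilon$ is arbitrary, (A4) implies that $\iota_R(1-R^2\mathcal L)^{-1}\iota_R^*\to(1-\mathcal G)^{-1}$ strongly. By functional calculus, $\iota_RP_{tR^2}\iota_R^*\to S_t$ strongly.

**Compactness.** Suppose that $v_R$ is bounded in $L^2$, that $\|(1-E_{kR})v_R\|_2\to0$ as $k\to\infty$ uniformly in $R$, and that $\iota_Rv_R\to U$ weakly. Then, for $t>0$,

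$$\iota_RP_{tR^2}v_R\to S_tU\quad\text{in norm}. \tag{B2}$$

Weak convergence follows from self-adjointness, so it suffices to prove compactness. The function $f=P_{tR^2}v_R$ satisfies $R^2\mathcal E(f)\le C$, and its spatial tails are uniformly small by (B1). The form $\mathcal E$ is the sum over degrees of the lattice Dirichlet energies of the kernels. Rellich's theorem therefore gives compactness in each degree.

It remains to control high degrees. Let $P^0$ be the SSEP semigroup, which acts on $\zeta_A$ by moving $A$ as an exclusion process. For fixed $k,\theta>0$ and large $R$, a random walker lies in $[-kR,kR]$ at time $2\theta R^2$ with probability at most some $q<1$, wherever it starts. Liggett's inequality bounds the row sums of the symmetric matrix $E_{kR}P^0_{2\theta R^2}E_{kR}\pi_m$ by $q^m$. Splitting $f=P^0_{\theta R^2}f+(1-P^0_{\theta R^2})f$, we get

$$\|E_{kR}\pi_{\ge n}f\|_2^2\le2q^n\|f\|_2^2+C\theta R^2\mathcal E(f).$$

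Letting $n\to\infty$ and then $\theta\to0$ proves (B2).

## APPENDIX C: DERIVATION OF THE DECAY BOUND (9)

We obtain a contraction over one change of scale by compactness and then iterate it, in the manner of Avellaneda and Lin [20]. Fix $p\ge2$ and define

$$[v]_R=\|v\|_p+\sup_{k\ge1}k^6\|(1-E_{kR})v\|_p,$$

$$q_m(v)=\sum_{|A|=m}\hat v(A)\quad(0\le m\le4),\qquad d_m(v)=\sum_{|A|=m}\hat v(A)\sum_{x\in A}x\quad(m=1,2).$$

For $m\le4$, the Cauchy–Schwarz inequality on dyadic shells gives

$$\sum_{|A|=m}|\hat v(A)|\Big(1+\max_{x\in A}\frac{|x|}R\Big)^2\le CR^{m/2}[v]_R. \tag{C1}$$

**Conserved moments.** For local $f$, one has $q_m(P_tf)=\chi^{m/2}\tilde f^{(m)}(\rho)/m!$. This follows by differentiating $\langle P_tf\rangle_\rho=\langle f\rangle_\rho$, which is justified by the finite speed of propagation. Hence all the $q_m$ vanish on $P_tj$, $P_t\xi_0$ and $P_t\phi_0$.

For a gradient, $d_m(P_t(f-\tau_1f))=-mq_m(f)$ is also constant in time. Now $\xi_0$ is the gradient of $f=\eta_0$, with mean $\rho$. Likewise $\phi_0$ is the gradient of $f=\eta_{-1}\eta_0+\eta_0\eta_1-\eta_{-1}\eta_1$, with mean $\rho^2$. Their span therefore has a basis $e_1,e_2$ such that

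$$d_m(P_te_k)=\delta_{mk}\qquad\text{for all }t. \tag{C2}$$

**One change of scale.** There is a constant $C$ with the following property. Let $b\ge3$, $\delta>0$, $R\ge R_0(b,\delta)$ and $T=P_{b^2R^2}$. If $q_0(v)=\dots=q_4(v)=0$, then

$$[Tv]_{bR}\le C(\ln b)^6\Big(b^{-5/2}[v]_R+\sum_{m=1,2}R^{-1-m/2}|d_m(v)|\Big), \tag{C3}$$

$$|d_m(Tv)-d_m(v)|\le\delta R^{1+m/2}[v]_R. \tag{C4}$$

Both bounds are uniform on compact sets of densities.

It suffices to check them along any sequence with $R\to\infty$, $\rho_R\to\rho$, $[v_R]_R=1$ and $\iota_Rv_R\to U$ weakly. By (C1), the kernels $U_m$ with $m\le4$ have zero integral and bounded second moments. The first moments of $U_1,U_2$ are given by $\bar d_m=\lim R^{-1-m/2}d_m(v_R)$.

The Fourier transforms of these symmetric kernels at wave vector $\mathbf k$ are thus bounded by $C|\bar d_m||\mathbf k|+C|\mathbf k|^2$ for $m=1,2$, and by $C|\mathbf k|$ for $m=3,4$. For higher degrees we use the heat kernel bound

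$$\|\pi_{\ge n}S_{b^2}\mathbf 1_{[-k,k]}\|\le C_n(k/b)^{n/2}, \tag{C5}$$

where the indicator acts on every variable. Apply Plancherel's formula for $m\le4$, and (C5) with $n=5$ on dyadic shells. Together with (B2), this gives

$$\lim\|Tv_R\|_2=\|S_{b^2}U\|\le C\big(b^{-5/2}+|\bar d_1|+|\bar d_2|\big).$$

To pass to $L^p$, fix $n\ge12p$. Hypercontractivity gives $\|\pi_{<n}Tv_R\|_p\le C\|Tv_R\|_2$, and shows that $\pi_{\ge n}$ is bounded on $L^p$ and $L^{2p}$. By (B2) and (C5), the operator $\pi_{\ge n}TE_{\sqrt bR}$ has $L^2$ norm at most $Cb^{-n/4}$ for large $R$. Interpolating with $L^{2p}$, its $L^p$ norm is at most $Cb^{-n/(4p-4)}\le Cb^{-3}$. Also $\|(1-E_{\sqrt bR})v_R\|_p\le b^{-3}$. So $\|Tv_R\|_p$ obeys the same bound as $\|Tv_R\|_2$, with a larger constant.

Finally, splitting $v_R$ at radius $kbR/2$ and using (B1) gives

$$\|(1-E_{kbR})Tv_R\|_p\le\min\big\{2\|Tv_R\|_p,\ Ce^{-k/C}+C(kb)^{-6}\big\}.$$

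Use the first bound for $k$ up to a large multiple of $\ln b$, and the second beyond. This proves (C3).

By (C1) and (C3), the rescaled first moments of $Tv_R$ converge to those of $S_{b^2}U$. The heat equation conserves first moments, which proves (C4).

**Iteration.** Given $0<\epsilon<1/2$, choose $b$ so that $C(\ln b)^6\le b^\epsilon/2$, and take $\delta=b^{-6}/12$. Set $R_n=b^nR_0$, $t_0=0$ and $t_{n+1}=t_n+R_{n+1}^2$.

By (C2) and (C3), the numbers $X_n=R_n^{1+m/2}[P_{t_n}e_m]_{R_n}$ satisfy $X_{n+1}\le X_n/2+b^3$. Hence, beyond some fixed $n_0$,

$$[P_{t_n}e_m]_{R_n}\le3b^3R_n^{-1-m/2}. \tag{C6}$$

Put $a_m(n)=d_m(P_{t_n}j)$ and $v_n=P_{t_n}\big(j-\sum_ma_m(n)e_m\big)$, so that $d_m(v_n)=0$. With $T=P_{R_{n+1}^2}$,

$$v_{n+1}=Tv_n-\sum_md_m(Tv_n)P_{t_{n+1}}e_m,\qquad a_m(n+1)-a_m(n)=d_m(Tv_n).$$

For $n\ge n_0$, equations (C3), (C4) and (C6) give

$$[v_{n+1}]_{R_{n+1}}\le\big(\tfrac12b^{-5/2+\epsilon}+6\delta b^3\big)[v_n]_{R_n}\le b^{-5/2+\epsilon}[v_n]_{R_n}.$$

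So $[v_n]_{R_n}\le CR_n^{-5/2+\epsilon}$. By (C4), $a_m(n)$ converges to a limit $a_m$, with $|a_m(n)-a_m|\le CR_n^{(m-3)/2+\epsilon}$.

Set $\hat\jmath=j-\sum_ma_me_m$. Using (C6) once more, $\|P_{t_n}\hat\jmath\|_p\le CR_n^{-5/2+\epsilon}$. Since $t_n$ is of order $R_n^2$ and $P_t$ is a contraction, this is (9).

It remains to check that $a_1,a_2$ do not depend on $p$ and $\epsilon$. The difference $e$ between two choices of $\hat\jmath$ lies in the span of $e_1,e_2$, and satisfies $\|P_te\|_2\le Ct^{-5/4+\epsilon/2}$ for some $\epsilon<1/2$. By (C2), and by (B1) at radius $\sqrt t\ln^2t$,

$$|d_m(e)|=|d_m(P_te)|\le Ct\,(\ln t)^4\|P_te\|_2+o(1)\to0.$$

Hence $e=0$. ∎

## REFERENCES

[1] C. Appert-Rolland, B. Derrida, V. Lecomte and F. van Wijland, Phys. Rev. E **78**, 021122 (2008).

[2] L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim, Rev. Mod. Phys. **87**, 593 (2015).

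[3] S. Prolhac and K. Mallick, J. Phys. A **42**, 175001 (2009).

[4] A. Imparato, V. Lecomte and F. van Wijland, Phys. Rev. E **80**, 011131 (2009).

[5] T. Bodineau, B. Derrida, V. Lecomte and F. van Wijland, J. Stat. Phys. **133**, 1013 (2008).

[6] B. Dagallier, arXiv:2310.16793.

[7] S. R. S. Varadhan, in *Asymptotic Problems in Probability Theory*, Pitman Res. Notes Math. Ser. **283**, 75 (1993).

[8] T. Funaki, K. Uchiyama and H.-T. Yau, IMA Vol. Math. Appl. **77**, 1 (1996).

[9] T. Funaki, C. Gu and H. Wang, arXiv:2404.12234.

[10] C. Gu and L. Yang, arXiv:2509.20797.

[11] C. Gu and B. Zhou, arXiv:2607.01629.

[12] C. Kipnis and C. Landim, *Scaling Limits of Interacting Particle Systems* (Springer, 1999).

[13] T.-Y. Lee and H.-T. Yau, Ann. Probab. **26**, 1855 (1998).

[14] R. O'Donnell, *Analysis of Boolean Functions* (Cambridge University Press, 2014), Chap. 10.

[15] T. M. Liggett, *Interacting Particle Systems* (Springer, 1985).

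[16] C. Bernardin, Stochastic Process. Appl. **101**, 43 (2002).

[17] P. Gonçalves and M. Jara, Arch. Ration. Mech. Anal. **212**, 597 (2014).

[18] T. Komorowski, C. Landim and S. Olla, *Fluctuations in Markov Processes* (Springer, 2012).

[19] E. Janvresse, C. Landim, J. Quastel and H.-T. Yau, Ann. Probab. **27**, 325 (1999).

[20] M. Avellaneda and F.-H. Lin, Comm. Pure Appl. Math. **40**, 803 (1987).
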